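\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\sF}{\mathsf{F}}
\newcommand{\Ent}{\mathbf{H}}
\newcommand{\Leb}{m_{\bR}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Lip}{\operatorname{Lip}}
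\newcommand{\tp}{{}^{\mathrm t}}

\begin{document}

\title[Lattice points in four-dimensional ellipsoids]{Twisted horocycle averages and lattice points in four-dimensional ellipsoids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We obtain a power saving in the lattice point problem for irrational ellipsoids in dimension four. If a positive definite quaternary form $Q$ is not extremely well approximable by rational forms, then the number of integral vectors with $Q(m)\le T$ differs from the volume of the ellipsoid by $O(T^{1-\delta})$ for some $\delta>0$. The Diophantine condition is also necessary. Such a power saving was known in five or more variables.

The proof has two ingredients. The first is a bound for a moment of the Margulis function on the space of symplectic lattices, of order larger than the critical exponent $\frac12$. The second is a polynomial decay estimate for averages along expanding horocycles twisted by an additive character. It is proved by an entropy argument and uses no equidistribution theorem.
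\end{abstract}

\maketitle

\section{Introduction}

Let $Q(x)=\tp xAx$ be a positive definite quadratic form in $n$ variables. The lattice point problem for ellipsoids asks for the size of
$$\cE_Q(T):=\#\{m\in\bZ^n:Q(m)\le T\}-\operatorname{Vol}\{x\in\bR^n:Q(x)\le T\}.$$
Landau \cite{Lan15} proved that $\cE_Q(T)\ll T^{\frac n2-\frac n{n+1}}$. If $Q$ is \emph{rational}, that is, proportional to an integral form, the jumps of the counting function prevent $\cE_Q(T)$ from being $o(T^{\frac n2-1})$.

For $n\ge5$ the problem is well understood at this order. Following work of Bentkus and G\"otze \cite{BG97,BG99} for $n\ge9$, G\"otze \cite{Got04} showed that $\cE_Q(T)\ll T^{\frac n2-1}$ for all $Q$, and that $\cE_Q(T)=o(T^{\frac n2-1})$ for irrational $Q$. For Diophantine forms, the effective estimates of Buterus, G\"otze, Hille and Margulis \cite{BGHM22} save a power of $T$.

These arguments break down for $n=4$, where Landau's bound is $T^{6/5}$. Walfisz \cite{Wal63} obtained $O(T(\log T)^{2/3})$ for the sphere, and Jarn\'ik \cite{Jar28} obtained $O(T^{1+\epsilon})$ for diagonal forms. To our knowledge, no bound below $T$ was available under a general Diophantine hypothesis. We prove such a bound here, under the type of condition that appears in \cite{EMM05,Kim24}.

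\begin{defi}
For $M>1$ we call $Q$ of \emph{type} $M$ if there is $c>0$ such that
$$\|A-\beta B\|\ge c\|B\|^{-M}$$
for every $\beta\in\bR$ and every nonzero integral matrix $B$. A form that is of no finite type is \emph{extremely well approximable} (EWA). In particular, rational forms are EWA.
\end{defi}

\begin{thm}[Power saving]\label{thm:main}
For every $M>1$ there is $\delta=\delta(M)>0$ such that every positive definite quaternary form $Q$ of type $M$ satisfies
$$\#\{m\in\bZ^4:Q(m)\le T\}=\frac{\pi^2}{2\sqrt{\det A}}\,T^2+O_Q(T^{1-\delta})\qquad(T\ge1).$$
\end{thm}

The hypothesis cannot be weakened.

\begin{thm}[Characterization]\label{thm:char}
A positive definite quaternary form $Q$ satisfies $\cE_Q(T)=O(T^{1-\delta})$ for some $\delta>0$ if and only if it is not EWA.
\end{thm}

\begin{remark}
A form is of finite type as soon as one ratio of two of its coefficients is irrational and not a Liouville number. Thus Theorem~\ref{thm:main} covers every irrational form with algebraic coefficients.

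In spectral terms, let a flat four-dimensional torus be such that the form on its dual lattice is of type $M$. Then Weyl's law for the eigenvalues up to $\lambda^2$ holds with remainder $O(\lambda^{2-2\delta})$. Theorem~\ref{thm:main} also shows that the gaps between the values of $Q$ near $T$ are $O(T^{-\delta})$, a quantitative form of the property that Davenport and Lewis \cite{DL72} conjectured for $n\ge5$.

Our $\delta$ is effective but extremely small, and we do not approach the expected exponent $\frac34+\epsilon$.
\end{remark}

\subsection{Moments beyond the critical exponent}
As in \cite{Got04}, we write the counting function as an integral of the theta series $\theta(z)=\sum_{m}e^{\pi izQ(m)}$ along the line $\operatorname{Im}z=1/T$. The size of $\theta$ is governed by a lattice in $\bR^8$.

Write $v=(v^+,v^-)\in\bR^4\times\bR^4$, and put $\omega(v,w)=v^+\cdot w^--v^-\cdot w^+$. A \emph{symplectic lattice} is a lattice $g\bZ^8$ with $g\in\Sp_8(\bR)$. The form $\omega$ takes integer values on it. The group $H=\SL_2(\bR)$ acts on $\bR^8=\bR^2\otimes\bR^4$ preserving $\omega$, and contains the elements
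$$a_tv=(e^{t/2}v^+,e^{-t/2}v^-),\qquad u_rv=(v^++rv^-,v^-).$$
To $Q$ we attach $g_Q=\operatorname{diag}(A^{-1/2},A^{1/2})$ and $\Delta_Q=g_Q\bZ^8$. For a symplectic lattice $\Lambda$ with successive minima $\lambda_1\le\dots\le\lambda_8$, set
$$\alpha(\Lambda):=\prod_{j=1}^4\max\big(1,\lambda_j(\Lambda)^{-1}\big).$$
Up to a bounded factor this is the Margulis function of \cite{EMM98}. We shall see that
$$|\theta(-r+ie^{-t})|\ll e^t\alpha(a_tu_r\Delta_Q)^{1/2}.$$
We therefore need $\alpha^{1/2}$ to be uniformly integrable along these horocycles. The exponent $\frac12$ is critical: for the sum of four squares, $\Delta_Q$ is a sum of four copies of $\bZ^2$, and the moment of order $\frac12$ is unbounded in $t$.

Put $I_L:=\{r\in\bR:L\le|r|\le2L\}$.

\begin{thm}[Moment estimate]\label{thm:moment}
For every $M>1$ there is $\delta_1=\delta_1(M)>0$ such that every positive definite quaternary form $Q$ of type $M$ satisfies
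$$\sup_{t\ge0}\ \sup_{L\ge e^{-t/2}}\ \frac1L\int_{I_L}\alpha(a_tu_r\Delta_Q)^{\frac12+\delta_1}\,dr<\infty.$$
\end{thm}

The strategy for passing the critical exponent is due to Kim \cite{Kim24}, who introduced it for indefinite ternary forms. One first locates the set on which the critical estimate is attained. One then shows that several lattice points near this set force the lattice to be near a closed orbit. Finally, an avoidance estimate shows that this is rare.

In \cite{Kim24} the set is the light cone, and five nearly isotropic vectors produce a rational form. Here it is the family of Lagrangian subspaces $\ell\otimes\bR^4$, with $\ell$ a line in $\bR^2$, and three rational subspaces near this family produce a rational copy of $\SL_2$. Since $Q$ is definite, a weak type bound holds at the critical exponent itself. We use it in place of Kim's iteration of a modified height function.

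\subsection{Twisted averages}
In four variables the typical size of $\theta$ is already $T$, so Theorem~\ref{thm:moment} alone cannot give Theorem~\ref{thm:main}. We need cancellation against the character $e^{-\pi iTr}$. For integral forms this is provided by Kloosterman's method \cite{Klo26}. The next theorem replaces it for real forms.

Let $G$ be the metaplectic double cover of $\Sp_8(\bR)$. The group $H$ lifts to $G$ (see \S\ref{subsec:theta}). Let $\Gamma$ be a subgroup of finite index in the preimage of $\Sp_8(\bZ)$, and put $X=G/\Gamma$. A point $g\Gamma$ determines the lattice $g\bZ^8$, so $\lambda_j$ and $\alpha$ are functions on $X$. We write $\|f\|_{\Lip}$ for the sum of the supremum norm and the Lipschitz constant of $f$, with respect to a right invariant Riemannian metric on $G$.

\begin{thm}[Twisted averages]\label{thm:twisted}
There is an absolute constant $\delta_0>0$ with the following property. Let $x\in X$ and $t\ge1$, and suppose that
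\begin{equation}\label{eq:nondiv}
\Leb\big(\{r\in[0,1]:\lambda_1(a_nu_rx)\le\rho\}\big)\le C_0\rho^2\qquad\big(\rho>0,\ \tfrac45t\le n\le t\big).
\end{equation}
Then for every Lipschitz function $f$ on $X$ and every interval $I\subset[0,1]$,
$$\Big|\int_If(a_tu_rx)\,e^{\pi ie^tr}\,dr\Big|\ll_{\Gamma,C_0}\|f\|_{\Lip}\,e^{-\delta_0t}.$$
\end{thm}

Apart from the non-divergence condition \eqref{eq:nondiv}, nothing is assumed about $x$. In particular, the theorem does not say where the horocycle equidistributes.

\subsection{Related results}
Kim's method has been applied to theta functions on a product of three copies of $\SL_2(\bR)/\SL_2(\bZ)$ by Kim, Marklof and Welsh \cite{KMW26}, and to determinant forms by Kim and Oh \cite{KO26}. Our avoidance estimate is an instance of the linearization technique of Dani and Margulis \cite{DM93}.

On quotients of $\SL_2(\bR)$, polynomial bounds for twisted horocycle averages are due to Venkatesh \cite{Ven10} and to Flaminio, Forni and Tanis \cite{FFT16}. Venkatesh deduces them from effective equidistribution and mixing. In higher rank, polynomial equidistribution of $\SL_2$-horocycles is known in certain spaces \cite{LMW22,LMWY25,LMY26}, but we know of no such theorem for $H<\Sp_8(\bR)$.

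Our proof of Theorem~\ref{thm:twisted} compares forward and backward entropy, an idea taken from Margulis and Tomanov \cite{MT94}. It works at finitely many scales, in the manner of Hochman \cite{Hoc14}. Lemma~\ref{lem:projection} is an elementary entropy version of the subcritical projection estimates used by B\'enard and He \cite{BH24}.

\subsection{Structure of the paper}
Section~2 introduces the theta function and outlines the proofs. Section~3 contains the estimate at the critical exponent, and Section~4 the closing lemma and the avoidance estimate. They are combined in Section~5 to give Theorem~\ref{thm:moment}. Section~6, which is independent of Sections~3--5, proves Theorem~\ref{thm:twisted}. Theorems~\ref{thm:main} and~\ref{thm:char} are derived in Section~7.

\section{Preliminaries and overview of the proofs}

Implied constants may depend on $Q$, except in Section~6. We use the Euclidean norm for vectors and the Hilbert--Schmidt norm for matrices.

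\subsection{Symplectic lattices}\label{subsec:lattices}
Let $\Lambda$ be a symplectic lattice. Among five independent vectors of $\Lambda$ there are two with $|\omega(v,w)|\ge1$. Hence $\lambda_5(\Lambda)\ge1$. By Minkowski's second theorem, $\lambda_8\ll\lambda_1^{-7}$, and $\Lambda$ has a basis matrix $g$ with $\|g^{\pm1}\|\ll\lambda_1^{-O(1)}$.

A linear map that preserves $\Lambda$ and is within $\lambda_1/(2\lambda_8)$ of the identity must be the identity. Therefore the injectivity radius of $X$ at $y$ is $\gg\lambda_1(y)^8$.

\subsection{The theta function}\label{subsec:theta}
The elements of $G$ are the pairs $(g,\phi)$, where $g=\left(\begin{smallmatrix}*&*\\C&D\end{smallmatrix}\right)\in\Sp_8(\bR)$ and $\phi$ is a holomorphic square root of $\det(CZ+D)$ on the Siegel upper half-space. The product is
$$(g,\phi)(g',\phi')=\big(gg',(\phi\circ g')\phi'\big).$$
We lift $\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in H$ by requiring $\phi(zI)=(cz+d)^2$, and we lift $g_Q$ by $\phi=(\det A)^{1/4}$.

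Write $Z[m]=\tp mZm$ and $\vartheta(Z)=\sum_{m\in\bZ^4}e^{\pi iZ[m]}$. For $\gamma$ in a subgroup of finite index of $\Sp_8(\bZ)$, one has $\vartheta(\gamma Z)=\zeta\det(CZ+D)^{1/2}\vartheta(Z)$ with $\zeta^8=1$; see \cite[Ch.~II, \S5]{Mum83}. So we may choose $\Gamma$ such that $\vartheta(\gamma Z)=\phi(Z)\vartheta(Z)$ for all $(\gamma,\phi)\in\Gamma$. Then
$$\Theta(g\Gamma):=\phi(iI)^{-1}\vartheta(g_1\cdot iI),\qquad\text{where }g^{-1}=(g_1,\phi),$$
is a well defined function on $X$. With $x_Q=g_Q\Gamma$ we have
\begin{equation}\label{eq:Thetatheta}
\Theta(a_tu_rx_Q)=(\det A)^{1/4}e^{-t}\,\theta(-r+ie^{-t}).
\end{equation}

The following bound is essentially the one used in \cite{Got04,BGHM22}.

\begin{lem}\label{lem:theta}
The function $\Theta$ and its gradient are $O(\alpha^{1/2})$ on $X$.
\end{lem}

\begin{proof}
Let $g_1\cdot iI=U+iV$. Then
$$|\Theta(g\Gamma)|=(\det V)^{1/4}|\vartheta(U+iV)|,\qquad |g(n,k)|^2=V^{-1}[n-Uk]+V[k].$$
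Expand $|\vartheta|^2$ with summation variables $w\pm\frac k2$, and apply Poisson summation in $w$. This gives
\begin{align*}
|\vartheta(U+iV)|^2&=\sum_{k\in\bZ^4}e^{-\frac\pi2V[k]}\sum_{w\in\bZ^4+k/2}e^{-2\pi V[w]+2\pi iw\cdot Uk}\\
&\le\det(2V)^{-1/2}\sum_{v\in g\bZ^8}e^{-\frac\pi2|v|^2}.
\end{align*}
The last sum is $\ll\prod_{j\le8}(1+\lambda_j^{-1})\ll\alpha$, because $\lambda_5\ge1$.

For the gradient, consider the holomorphic function $\vartheta_g(Z)=\phi(Z)^{-1}\vartheta(g_1Z)$. If $g'^{-1}=(g_1',\phi')$, then $\Theta(g'g\Gamma)=\phi'(iI)^{-1}\vartheta_g(g_1'\cdot iI)$. Since $\log\alpha$ is Lipschitz, $\vartheta_g\ll\alpha(g\Gamma)^{1/2}$ on a fixed neighborhood of $iI$. Cauchy's estimates finish the proof.
\end{proof}

\subsection{Outline of the proofs}
In Section~3 we show that $\lambda_1(a_tu_r\Delta_Q)\le\rho$ for a proportion $O(\rho^2)$ of the values of $r$. Since $\alpha\le\max(1,\lambda_1^{-4})$, this is exactly the critical bound. It is wasteful unless the first four minima are comparable. So it suffices to improve the exponent $2$ for the event $\lambda_4\le\rho$. If this event is frequent, it occurs at many triples of nearby values of $r$. Each triple produces a rational tensor close to an $H$-invariant tensor, and the Diophantine condition shows that this happens rarely.

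For Theorem~\ref{thm:twisted}, suppose that the twisted integral is large. Let $F(\ell)$ be the entropy of the last $\ell$ steps of the trajectory $n\mapsto a_nu_rx$, $n\le t$. Two pieces of the horocycle that are displaced from each other within an $H$-orbit are sheared under $a_n$, so they cannot both correlate with the character. Hence, shortly before time $t$, the only entropy along $H$ is that in the direction of $u_r$. We show that this forces $F(\ell)/\ell$ to drop by $\frac14$ whenever $\ell$ is multiplied by $2^{10}$. This is impossible, since $F(\ell)/\ell$ lies between $0$ and $10$.

\section{Short vectors}

Fix $0<c_Q<1$ such that every $v\in\Delta_Q$ satisfies $|v^\pm|\ge c_Q$ whenever $v^\pm\ne0$. For $W,Y>0$ put
$$\cS(W,Y):=\{r\in\bR:\ \tfrac W2<|v^-|\le W\text{ and }|v^++rv^-|\le Y\text{ for some }v\in\Delta_Q\}.$$
The next lemma is in the spirit of the multiplicative inequality of \cite{BG97}. It is the place where we use that $Q$ is definite.

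\begin{lem}[Local estimate]\label{lem:local}
If $WY\le\frac1{10}$, then for every interval $J$,
$$\Leb(\cS(W,Y)\cap J)\ll(1+|J|W^2)\,Y/W.$$
\end{lem}

\begin{proof}
Sort the vectors into $O(1)$ classes according to the direction of $v^-$, so that $v^-\cdot w^-\ge W^2/8$ within each class. Let $r,r'\in\cS(W,Y)$ come from vectors $v,w$ in the same class, and suppose that $|r-r'|\le\frac12W^{-2}$. We have
$$\omega(v,w)=(v^++rv^-)\cdot w^--v^-\cdot(w^++r'w^-)+(r'-r)\,v^-\cdot w^-.$$
So $|\omega(v,w)|\le2WY+\frac12<1$, and hence $\omega(v,w)=0$. The same identity now gives $|r-r'|\le16Y/W$. Thus an interval of length $\frac12W^{-2}$ meets $\cS(W,Y)$ in measure $O(Y/W)$.
\end{proof}

\begin{lem}[Critical estimate]\label{lem:critical}
Let $L,W>0$ and $0<Y\le\frac{c_Q}2\min(1,L)$. Consider the set of $r\in I_L$ for which some nonzero $v\in\Delta_Q$ satisfies $|v^-|\le W$ and $|v^++rv^-|\le Y$. This set has measure $O(LWY)$, and every such $v$ has $|v^-|\gg\max(1,L^{-1})$. In particular, if $e^n\ge\max(1,L^{-2})$, then
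\begin{equation}\label{eq:critical}
\Leb\big(\{r\in I_L:\lambda_1(a_nu_r\Delta_Q)\le\rho\}\big)\ll L\rho^2\qquad(\rho>0).
\end{equation}
\end{lem}

\begin{proof}
If $v^-=0$ then $|v^+|\le Y<c_Q$, and if $v^+=0$ then $|v^-|\le Y/L<c_Q$. Both are impossible. Hence $|v^-|\ge c_Q$, and $2L|v^-|\ge|v^+|-Y\ge c_Q/2$.

The measure bound is trivial unless $WY\le\frac1{10}$. In that case the set is covered by the sets $\cS(W',Y)$ with $W'=2^{-i}W$, $i\ge0$, and $LW'^2\gg1$. By Lemma~\ref{lem:local} each of them contributes $O(LW'Y)$, and we sum over $i$.

For \eqref{eq:critical} we may assume $\rho\le c_Q/2$, and we take $W=\rho e^{n/2}$ and $Y=\rho e^{-n/2}$.
\end{proof}

\section{Avoidance estimates}

Let $\cK(\epsilon)$ be the set of symplectic lattices that contain four linearly independent vectors with $|v^-|\le1$ and $|v^+|\le\epsilon$. The aim of this section is the following statement.

\begin{prop}[Avoidance estimate]\label{prop:avoid}
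Let $Q$ be of type $M$. There are $\sigma=\sigma(M)\in(0,\frac13)$ and $\rho_0=\rho_0(Q)>0$ with the following property. Let $0<\rho<\rho_0$ and $K=\rho^{-\sigma}$. Let $L>0$ and $P=e^{n/2}$ satisfy $\rho^2/P\le\frac{c_Q}2\min(1,L)$. Then every $P^{-2}$-separated subset $\cR$ of
$$\{r\in I_L:a_nu_r\Delta_Q\in\cK(\rho^2)\}$$
has $O(LP^2K^{-4})$ elements.
\end{prop}

\subsection{A closing lemma}
Let $E_{ij}$ be the $2\times2$ matrix units, acting on the first factor of $\bR^8=\bR^2\otimes\bR^4$. Put
$$F_0:=\sum_{i,j=1}^2E_{ij}\otimes E_{ji}\in\operatorname{End}(\bR^8\otimes\bR^8).$$
This operator exchanges the two copies of $\bR^2$. So it does not depend on the basis of $\bR^2$, and it is fixed by $H$ under the action $g\cdot F=(g\otimes g)F(g\otimes g)^{-1}$. We say that $F$ has \emph{denominator $q$ on $\Lambda$} if $qF$ maps $\Lambda\otimes\Lambda$ into itself.

\begin{lem}[Closing lemma]\label{lem:closing}
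There is an absolute constant $C_1$ such that the following holds for large $K$ and $\epsilon\le K^{-C_1}$. Let $\lambda_1(\Lambda)\ge K^{-2}$. Suppose that $u_{s_i}\Lambda\in\cK(\epsilon)$ for $i=0,1,2$, where $s_0=0$ and $1\le|s_i-s_j|\le K^4$ for $i\ne j$. Then there is $F$ with denominator $q\le K^{C_1}$ on $\Lambda$ such that $\|F-F_0\|\le K^{C_1}\epsilon$.
\end{lem}

\begin{proof}
By assumption there are $8\times4$ matrices $\mathbf v_i$, with independent columns in $\Lambda$, of the form
$$\mathbf v_i=\begin{pmatrix}-s_iV_i\\V_i\end{pmatrix}+O(\epsilon),\qquad\|V_i\|\ll1.$$
Since $\lambda_1(u_{s_i}\Lambda)\gg K^{-6}$, the columns of $u_{s_i}\mathbf v_i$ span a lattice of covolume $\gg K^{-24}$. This covolume equals $|\det V_i|+O(\epsilon)$, so $|\det V_i|\gg K^{-24}$.

Let $\Omega$ be the matrix of $\omega$. For $i\ne j$, the matrix
$$M_{ji}:=\tp{\mathbf v}_j\Omega\mathbf v_i=(s_i-s_j)\,\tp V_jV_i+O(K^4\epsilon)$$
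is integral and invertible, with $\|M_{ji}^{\pm1}\|\le K^{O(1)}$. Put $\pi_{ij}:=\mathbf v_iM_{ji}^{-1}\,\tp{\mathbf v}_j\Omega$. Then $(\det M_{ji})\pi_{ij}$ maps $\Lambda$ into itself.

If we replace each $\mathbf v_i$ by its main term, $\pi_{ij}$ changes by at most $K^{O(1)}\epsilon$. It then becomes the projection onto $\ell_i\otimes\bR^4$ along $\ell_j\otimes\bR^4$, where $\ell_i=\bR(-s_i,1)$. Choose a basis $e_1,e_2$ of $\bR^2$ with $e_1\in\ell_0$, $e_2\in\ell_1$ and $e_1+e_2\in\ell_2$. The matrix units in this basis are within $K^{O(1)}\epsilon$ of
$$E_{11}'=\pi_{01},\qquad E_{22}'=\pi_{10},\qquad E_{21}'=\pi_{21}-\pi_{01},\qquad E_{12}'=\pi_{20}-\pi_{10}.$$
We take $F=\sum_{i,j}E'_{ij}\otimes E'_{ji}$ and $q=(\det M_{01}\det M_{02}\det M_{12})^2$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:avoid}}
Put $\epsilon_0=K^{-C_2M}$, where $C_2$ is a large absolute constant. We take $\sigma$ small in terms of $M$ and $C_2$, and then $\rho_0$ small. We may assume $\cR\ne\emptyset$, so that $P\gg\max(1,L^{-1})$ by Lemma~\ref{lem:critical}.

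\textbf{Step 1.} \emph{We have $LP^2\ge K^4$.}

Suppose not. Then $P$, $LP$ and $L^{-1}$ are all $O(K^4)$. A point $r\in\cR$ gives integral $4\times4$ matrices $\mathbf n,\mathbf m$ of norm $O(K^4)$ such that $\binom{\mathbf n}{\mathbf m}$ has rank four and $\mathbf n+rA\mathbf m=O(\rho^2)$.

If $\mathbf m$ were singular, it would annihilate a nonzero integral vector $c=O(K^{12})$. Then $\mathbf nc=O(K^{12}\rho^2)$ would vanish as well, contradicting the rank. Hence $A+r^{-1}\mathbf n\mathbf m^{-1}=O(K^{16}\rho^2)$. The integral matrix $\mathbf n\operatorname{adj}(\mathbf m)$ is thus nonzero, and its norm is $O(K^{16})$. The type $M$ condition gives $K^{16}\rho^2\gg K^{-16M}$, which is false for small $\sigma$.

\textbf{Step 2.} \emph{Reduction to good points.}

For $r\in\cR$ let $N_r$ be the interval of length $P^{-2}$ centered at $r$. These intervals do not overlap, lie in $[-3L,3L]$, and have at least half of their length in $I_L$.

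If $\lambda_1(a_nu_r\Delta_Q)<K^{-2}$, then $\lambda_1(a_nu_{r'}\Delta_Q)<2K^{-2}$ for all $r'\in N_r$. By Lemma~\ref{lem:critical} with $W=2PK^{-2}$ and $Y=2P^{-1}K^{-2}$, there are $O(LP^2K^{-4})$ such points $r$. There are also only $O(LP^2K^{-4})$ points of $\cR$ that are not followed by two further points of $\cR$ within distance $K^4P^{-2}$. Let $\cG$ be the set of the remaining points. It suffices to bound $\#\cG$.

Let $r\in\cG$. Since $a_nu_{r+sP^{-2}}=u_sa_nu_r$, Lemma~\ref{lem:closing} applies to $a_nu_r\Delta_Q$ with $\epsilon=\rho^2$. Pulling back by $a_nu_r$, we obtain $F_r$ with denominator $q_r\le K^{C_1}$ on $\Delta_Q$ such that the function
$$d_r(r'):=\|(a_nu_{r'})\cdot F_r-F_0\|$$
is $O(K^{C_1}\rho^2)$ on $N_r$. Note that $d_r^2$ is a polynomial of degree at most $8$. Let $J_r$ be the connected component of $\{r'\in[-3L,3L]:d_r(r')\le\epsilon_0\}$ that contains $r$.

\textbf{Step 3.} \emph{We have $J_r\ne[-3L,3L]$, and hence $\max_{J_r}d_r=\epsilon_0$.}

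Suppose that $J_r=[-3L,3L]$. Decompose $F_r-F_0$ under $H$, and let $Z$ be its component in an irreducible summand of dimension $2j+1$. The highest weight coordinate of $u_{r'}\cdot Z$ is a polynomial of degree at most $2j$ in $r'$, and its coefficients are fixed nonzero multiples of the coordinates of $Z$. This polynomial is $O(\epsilon_0P^{-2j})$ on $[-3L,3L]$. Therefore
$$\|Z\|\ll\epsilon_0P^{-2j}\max(1,L^{-1})^{2j}\ll\epsilon_0.$$
So $\|F_r-F_0\|\ll\epsilon_0$.

Now $q_r\,g_Q^{-1}\cdot F_r$ is an integral matrix, and the numbers $(A^{-1})_{11}A_{ik}$ occur among the entries of $g_Q^{-1}\cdot F_0$. Hence there is an integral matrix $B$ with $\|(A^{-1})_{11}A-q_r^{-1}B\|\ll\epsilon_0$. It is nonzero and has norm $O(q_r)$. The type $M$ condition gives $\epsilon_0\gg K^{-C_1M}$, which is false for large $C_2$.

\textbf{Step 4.} \emph{If $r,r'\in\cG$ and $r'\in J_r$, then $F_{r'}=F_r$.}

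Let $\Lambda'=a_nu_{r'}\Delta_Q$. The operator $q_rq_{r'}(a_nu_{r'})\cdot(F_r-F_{r'})$ preserves $\Lambda'\otimes\Lambda'$ and has norm at most $2K^{2C_1}\epsilon_0$. Since $\lambda_1(\Lambda')\ge K^{-2}$, the lattice $\Lambda'$ has a basis matrix $g$ with $\|g^{\pm1}\|\le K^{O(1)}$. In this basis the operator is an integral matrix of norm less than $1$, so it vanishes.

\textbf{Step 5.} \emph{Conclusion.}

By Step 4, for every $r'\in\cG\cap J_r$ the interval $N_{r'}$ lies in the part of $J_r$ on which $d_r\ll K^{C_1}\rho^2$. By Step 3 and the Remez inequality for $d_r^2$,
$$\#(\cG\cap J_r)\,P^{-2}\ll(K^{C_1}\rho^2/\epsilon_0)^{1/4}|J_r|\le K^{-4}|J_r|.$$
A minimal subfamily of the intervals $J_r$ that covers $\cG$ has multiplicity at most two. Summing over such a subfamily gives $\#\cG\ll LP^2K^{-4}$. \qed

\section{Proof of the moment estimate}

\begin{prop}[Four short vectors]\label{prop:four}
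Let $Q$ be of type $M$, and let $e^t\ge\max(1,L^{-2})$. Then
$$\Leb\big(\{r\in I_L:\lambda_4(a_tu_r\Delta_Q)\le\rho\}\big)\ll L\rho^{2+2\sigma}\qquad(\rho>0).$$
\end{prop}

\begin{proof}
We may assume that $\rho$ is small. Call the set $S$, and put
$$K=\rho^{-\sigma},\qquad P=e^{n/2}=\rho e^{t/2},\qquad Y=\rho^2/P.$$
For $r\in S$ there are four independent $v\in\Delta_Q$ with $|v^-|\le P$ and $|v^++rv^-|\le Y$. This says that $a_nu_r\Delta_Q\in\cK(\rho^2)$. By Proposition~\ref{prop:avoid}, $S$ is covered by $O(LP^2K^{-4})$ intervals of length $2P^{-2}$.

By Lemma~\ref{lem:critical}, the points $r$ for which one of these vectors has $|v^-|\le PK^{-2}$ form a set of measure $O(L\rho^2K^{-2})$. The other points lie in the sets $\cS(W,Y)$ with $W=2^{-i}P$ and $PK^{-2}\le W\le P$. By Lemma~\ref{lem:local}, they occupy measure $O(K^2Y/P)$ in each of the covering intervals. Altogether
$$\Leb(S)\ll L\rho^2K^{-2}+LP^2K^{-4}\cdot K^2\rho^2P^{-2}\ll L\rho^{2+2\sigma}.\qedhere$$
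\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:moment}]
Let $\beta=\sigma/20$ and $R\ge1$. If $\alpha>R$, then $\lambda_1\le R^{-1/4-\beta}$ or $\lambda_4\le R^{-1/4+3\beta}$. By \eqref{eq:critical} and Proposition~\ref{prop:four},
\begin{align*}
L^{-1}\Leb\big(\{r\in I_L:\alpha(a_tu_r\Delta_Q)>R\}\big)&\ll R^{-\frac12-2\beta}+R^{-(\frac14-3\beta)(2+2\sigma)}\\
&\ll R^{-\frac12-\frac\sigma{10}},
\end{align*}
where we used $\sigma<\frac13$. The theorem follows with $\delta_1=\sigma/20$.
\end{proof}

\section{Twisted averages of bounded functions}

In this section we prove Theorem~\ref{thm:twisted} by contradiction. We may assume that $\|f\|_{\Lip}\le1$ and that $t$ is large in terms of $\Gamma$ and $C_0$. All implied constants are then absolute. Put
$$\varphi(r)=f(a_tu_rx)e^{\pi ie^tr},\qquad\eta=e^{-\delta_0t},$$
and suppose that $|\int_I\varphi|\ge\eta$. After multiplying $f$ by a constant of modulus one, we may assume that the integral is real and positive.

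\subsection{Conditioning}
Let
$$N=2^{440},\qquad D=\lfloor e^{t/(5N)}\rfloor,\qquad n_j=t-j\log D,\qquad y_j(r)=a_{n_j}u_rx$$
for $0\le j\le N$. Thus $j$ counts steps backwards from time $t$. The intervals $e^{-n_j}[i,i+1)$, $i\in\bZ$, are said to be of \emph{level} $j$. They form nested partitions, and we write $J_j(r)$ for the interval of level $j$ that contains $r$. A point of $X$ is \emph{thick} if $\lambda_1\ge\eta$.

\begin{lem}\label{lem:stopping}
There is a set $\cB\subset I$ with $\Leb(\cB)\ge\eta/4$ such that, for all $r\in\cB$ and $0\le j\le N$, the point $y_j(r)$ is thick, $J_j(r)\subset I$, and the mean of $\varphi$ over $J_j(r)$ has modulus at least $\eta/4$.
\end{lem}

\begin{proof}
Let $I'$ be the union of the intervals of level $N$ contained in $I$. Then $\int_{I'}\operatorname{Re}\varphi\ge3\eta/4$. Remove from $I'$ all intervals, of any level, on which the mean of $\operatorname{Re}\varphi$ is less than $\eta/4$. The removed set is a disjoint union of such intervals, so it contributes at most $\eta/4$ to the integral. Hence what remains has measure at least $\eta/2$. By \eqref{eq:nondiv}, the thickness conditions exclude a set of measure at most $(N+1)C_0\eta^2\le\eta/4$.
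\end{proof}

From now on $r$ is a uniformly distributed random point of $\cB$. We write $\Ent$ for Shannon entropy in base $D$, and put
$$\varepsilon:=\log(1/\eta)/\log D\le6N\delta_0.$$
The symbols $\lesssim$ and $\approx$ denote inequality and equality up to an additive error $O(\varepsilon)$. We say that $\xi$ \emph{determines} $\xi'$ if each value of $\xi$ is compatible with at most $\eta^{-O(1)}$ values of $\xi'$. In that case $\Ent(\xi'|\xi)\lesssim0$. The number of estimates added together below is bounded in terms of the absolute constant $N$, so the errors remain $O(\varepsilon)$.

\subsection{Boxes and their entropy}
Write an element of the Lie algebra of $G$ as
$$Y=\begin{pmatrix}Y^c+Y^0&Y^+\\Y^-&Y^c-Y^0\end{pmatrix},$$
where $Y^c$ is antisymmetric and $Y^+,Y^0,Y^-$ are symmetric $4\times4$ matrices. The component $Y^c$ commutes with $H$, and each of the other three has dimension $10$. Let $\mathfrak w$ be the subspace $Y^c=0$. For $Z\in\mathfrak w$ put
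$$Z(s,s'):=Z^+-(s+s')Z^0-ss'Z^-.$$
A direct computation gives
\begin{equation}\label{eq:polar}
(\Ad(u_s)Z)^+=Z(s,s),\qquad Z(s,s')=(\Ad(u_s)Z)^+-(s'-s)(\Ad(u_s)Z)^0.
\end{equation}

A triple $p=(p^+,p^0,p^-)$ of nonnegative integers is \emph{admissible} if $p^0\le p^++p^-$. For such $p$ define
$$\|Y\|_p:=\max\big(\|Y^c\|,\ D^{p^+}\|Y^+\|,\ D^{p^0}\|Y^0\|,\ D^{p^-}\|Y^-\|\big).$$
Admissibility gives $\|[Y,Y']\|_p\ll\|Y\|_p\|Y'\|_p$. By the Campbell--Hausdorff formula,
\begin{equation}\label{eq:BCH}
\|\log(e^Ye^{Y'})-Y-Y'\|_p\ll\|Y\|_p\|Y'\|_p
\end{equation}
when $\|Y\|_p$ and $\|Y'\|_p$ are small. Let $\varrho=\eta^9$, and let $B_p(C):=\{e^Y:\|Y\|_p\le C\varrho\}$. For bounded $C$ these boxes inject at thick points, by \S\ref{subsec:lattices}.

Choose a maximal family of points $y_*\in X$ such that the sets $B_p(\frac13)y_*$ are disjoint. By \eqref{eq:BCH} the sets $B_p(1)y_*$ cover $X$. Fix a measurable partition $\cP_p$ of $X$ with one atom for each \emph{center} $y_*$, contained in $B_p(1)y_*$. Comparing Haar measures in $G$, we see that if $q\le p$ coordinatewise, then
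\begin{equation}\label{eq:packing}
\text{any set }B_q(C)y\text{ meets }O_C\big(D^{10|p-q|_1}\big)\text{ atoms of }\cP_p.
\end{equation}
Here $|\cdot|_1$ is the $\ell^1$-norm. Define
$$\sH_j(p):=\Ent\big(\cP_p(y_j(r))\big),\qquad\sE_j(b):=\sH_j(b,b,b),\qquad\sF(\ell):=\sH_\ell(\ell,0,0).$$

\begin{lem}\label{lem:basic}
Let $p,p',q$ be admissible, and let $p\vee p'$ denote the coordinatewise maximum.
\begin{enumerate}
\item $\sH_j(0,0,0)\approx0$. If $q\le p$, then $\sH_j(q)\lesssim\sH_j(p)\lesssim\sH_j(q)+10|p-q|_1$.
\item If $j\ge1$ and $p^+\ge1$, then $\sH_j(p)\approx\sH_{j-1}(p^+-1,p^0,p^-+1)$.
\item If $q\le p$ and $q\le p'$, then $\sH_j(p\vee p')-\sH_j(p)\lesssim\sH_j(p')-\sH_j(q)$.
\end{enumerate}
\end{lem}

\begin{proof}
Since $X$ has finite volume, at most $\eta^{-O(1)}$ atoms of $\cP_{(0,0,0)}$ contain a thick point. The rest of (1) follows from \eqref{eq:packing}. So does (2), because conjugation by $a_{\log D}$ maps $B_p(C)$ onto $B_{(p^+-1,p^0,p^-+1)}(C)$.

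For (3), suppose that two thick points $y,y'$ share their atoms of both $\cP_p$ and $\cP_{p'}$. Then $y'=e^Yy=e^{Y'}y$ with $\|Y\|_p,\|Y'\|_{p'}\ll\varrho$, and $Y=Y'$ by injectivity. So the pair $(\cP_p,\cP_{p'})$ determines $\cP_{p\vee p'}$. Hence the left side of (3) is $\lesssim\Ent(\cP_{p'}|\cP_p)\lesssim\Ent(\cP_{p'}|\cP_q)$, and this is $\approx$ the right side.
\end{proof}

\subsection{Projection inequalities}

\begin{lem}[Projections]\label{lem:projection}
For $1\le b\le b'\le2b$ and $0\le j\le N$,
\begin{align}
\sH_j(b',b,b)-\sE_j(b)&\gtrsim\tfrac13\big(\sE_j(b')-\sE_j(b)\big),\label{eq:third}\\
\sH_j(b',b',b)-\sE_j(b)&\gtrsim\tfrac23\big(\sE_j(b')-\sE_j(b)\big).\label{eq:twothirds}
\end{align}
\end{lem}

\begin{proof}
\emph{Resampling.} Put $y=y_j(r)$. Given $r$, choose $r_1,r_2,r_3$ independently and uniformly from $\cB\cap J_j(r)$. Put $s_i=e^{n_j}(r_i-r)\in(-1,1)$ and $\mathbf s=(s_1,s_2,s_3)$. Each $r_i$ has the same law as $r$, and $y_j(r_i)=u_{s_i}y$.

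Given $r$, each $s_i$ is uniform on a set whose measure $\mu(r)$ is the relative density of $\cB$ in $J_j(r)$. We have $\bE[1/\mu]\le1/\Leb(\cB)\le4/\eta$. By Jensen's inequality,
\begin{equation}\label{eq:mu}
\bE\log_D(1/\mu)\lesssim0.
\end{equation}
It follows that the mutual information of $r$ and $\mathbf s$ is $O(\varepsilon)$, and that $\bE\log_D(2/|s_i-s_k|)\lesssim0$ for $i\ne k$.

\emph{Linear coordinates.} Let $\xi=\cP_{(b,b,b)}(y)$, with center $y_*$. Write $y=ke^Zy_*$, where $k$ centralizes $H$ and is within $O(\varrho)$ of the identity, and $Z\in\mathfrak w$ satisfies $\|Z\|\ll\varrho D^{-b}$. For two elements of this form,
\begin{equation}\label{eq:linear}
k_2e^{Z_2}(k_1e^{Z_1})^{-1}=k_2\exp\big(Z_2-Z_1+O(\varrho D^{-2b})\big)k_1^{-1}.
\end{equation}
Let $[\,\cdot\,]$ denote rounding to a grid of mesh $\varrho D^{-b'}$. Since $b'\le2b$, \eqref{eq:linear} shows that $(\xi,[Z])$ determines $\cP_{(b',b',b')}(y)$. Therefore
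\begin{equation}\label{eq:EZ}
\sE_j(b')-\sE_j(b)\lesssim\Ent([Z]\,|\,\xi)\lesssim\Ent([Z]\,|\,\xi,\mathbf s).
\end{equation}

Next, $u_{s_i}y=k\exp(\Ad(u_{s_i})Z)\,u_{s_i}y_*$. So $(\xi,s_i)$ determines $\cP_{(b,b,b)}(u_{s_i}y)$. For admissible $p\ge(b,b,b)$ this gives
\begin{equation}\label{eq:resample}
\sH_j(p)-\sE_j(b)\gtrsim\Ent\big(\cP_p(u_{s_i}y)\,|\,\xi,s_i\big)\ge\Ent\big(\cP_p(u_{s_i}y)\,|\,\xi,\mathbf s\big).
\end{equation}
The point $u_{s_i}y$ is thick. Hence injectivity, \eqref{eq:linear} and \eqref{eq:polar} show the following, given $(\xi,\mathbf s)$:
\begin{itemize}
\item $\cP_{(b',b,b)}(u_{s_i}y)$ determines $[Z(s_i,s_i)]$;
\item $\cP_{(b',b',b)}(u_{s_i}y)$ determines $[Z(s_i,s_k)]$ for every $k$.
\end{itemize}

\emph{Conclusion.} One can recover $Z$ linearly from the three matrices $Z(s_i,s_i)$. One can also recover it from the three matrices $Z(s_i,s_k)$ with $i<k$. In both cases the determinant of the system is a nonzero constant times $\prod_{i<k}(s_i-s_k)$. So the entropy of $[Z]$, given $\mathbf s$ and either of the two rounded triples, is $O(\varepsilon)$.

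By subadditivity, $\Ent([Z]|\xi,\mathbf s)\lesssim\sum_i\Ent([Z(s_i,s_i)]|\xi,\mathbf s)$. With \eqref{eq:EZ} and \eqref{eq:resample} this proves \eqref{eq:third}. For \eqref{eq:twothirds}, apply Han's inequality
$$2\Ent(V_1,V_2,V_3)\le\Ent(V_1,V_2)+\Ent(V_1,V_3)+\Ent(V_2,V_3)$$
to the three variables $[Z(s_i,s_k)]$, $i<k$, conditionally on $(\xi,\mathbf s)$. Any two of them share an index $i$, and so are determined by $\cP_{(b',b',b)}(u_{s_i}y)$.
\end{proof}

The correlation with the character is used only in the next lemma.

\begin{lem}[Gain from the twist]\label{lem:gain}
If $2\le j=2b\le N$, then
$$\sH_j(2b,b,b)-\sE_j(b)\gtrsim\tfrac13\big(\sE_j(2b)-\sE_j(b)\big)+\tfrac23b.$$
\end{lem}

\begin{proof}
We keep the notation of the previous proof, with $b'=2b$. Write $Z=Z_{\mathfrak h}+Z_\circ$, where the blocks of $Z_{\mathfrak h}$ are scalar and those of $Z_\circ$ are traceless. Thus $Z_{\mathfrak h}$ lies in the Lie algebra of $H$. We will prove that
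\begin{align}
\Ent([Z]\,|\,\xi,[Z_\circ])&\lesssim b,\label{eq:claim1}\\
\sH_j(2b,b,b)-\sE_j(b)&\gtrsim b+\Ent([Z_\circ(s_1,s_1)]\,|\,\xi,s_1).\label{eq:claim2}
\end{align}
These two claims suffice. Indeed, as in the proof of \eqref{eq:third}, the last entropy is $\gtrsim\frac13\Ent([Z_\circ]|\xi)$. By \eqref{eq:claim1} and \eqref{eq:EZ}, we have $\Ent([Z_\circ]|\xi)\gtrsim\sE_j(2b)-\sE_j(b)-b$.

\emph{Proof of \eqref{eq:claim1}.} Fix the values of $\xi$ and $[Z_\circ]$, and put $\hat y=\exp([Z_\circ])y_*$ and $a=a_{t-n_j}$. For $r\in\cB$ with these values, write $Z_{\mathfrak h}(s,s)=\psi_r(s)I$. Then $\psi_r$ is a real polynomial of degree at most two, with coefficients $O(\varrho D^{-b})$. For $|s|\le1$, \eqref{eq:polar} and the Campbell--Hausdorff formula give
$$u_sy_j(r)\in B_{(2b,0,0)}(O(1))\,u_{s+\psi_r(s)}\hat y.$$
Conjugation by $a$ moves this box to within $O(\varrho)$ of the identity. So
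$$f(au_sy_j(r))=f(au_{s+\psi_r(s)}\hat y)+O(\varrho).$$

Let $I(r)=e^{n_j}(J_j(r)-r)$, an interval of length one in $[-1,1]$. By Lemma~\ref{lem:stopping},
$$\Big|\int_{I(r)}f(au_sy_j(r))e^{\pi iD^{2b}s}\,ds\Big|\ge\frac\eta4.$$
Substitute $s'=s+\psi_r(s)$, so that $s=s'-\psi_r(s')+O(\varrho^2D^{-2b})$. This changes the phase, the Jacobian and the endpoints by $O(\varrho)$. Hence $|\langle\Phi,\chi_r\rangle|\ge\eta/8$ in $L^2([-1,1])$, where
$$\Phi(s)=f(au_s\hat y)e^{\pi iD^{2b}s},\qquad\chi_r(s)=\mathbf 1_{I(r)}(s)\,e^{\pi iD^{2b}\psi_r(s)}.$$
The function $\Phi$ does not depend on $r$.

Let $c(r)\in\bR^2$ be the pair of nonconstant coefficients of $\psi_r$. If $|c(r)-c(r')|\ge\eta^{-5}D^{-2b}$, then van der Corput's lemma gives $\langle\chi_r,\chi_{r'}\rangle\ll\eta^{5/2}$. Suppose that $l$ points are pairwise separated in this sense. Pairing $\Phi$ with a suitable combination of the $\chi_r$ with coefficients of modulus one, and using Cauchy--Schwarz, we get $(l\eta)^2\ll l+l^2\eta^{5/2}$. Hence $l\ll\eta^{-2}$.

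So $c(r)$ lies in $O(\eta^{-2})$ discs of radius $\eta^{-5}D^{-2b}$, and $[c(r)]$ takes at most $\eta^{-O(1)}$ values. The rounded constant coefficient of $\psi_r$ takes $O(D^b)$ values. This proves \eqref{eq:claim1}.

\emph{Proof of \eqref{eq:claim2}.} Put $s=s_1$, and let $\bar s$ be its rounding to the coarser mesh $\varrho D^{-b}$. Then $u_sy=ke^{Z'}u_{\bar s}y_*$, where $\|Z'\|\ll\varrho D^{-b}$ and
$$Z'^+=Z(s,s)+(s-\bar s)I+O(\varrho D^{-2b}).$$
Thus $(\xi,\bar s)$ determines $\cP_{(b,b,b)}(u_sy)$. As before, given $(\xi,\bar s)$, the atom $\cP_{(2b,b,b)}(u_sy)$ determines both
$$V_1=[Z_\circ(s,s)]\qquad\text{and}\qquad V_2=[\psi_r(s)+s-\bar s].$$
The left side of \eqref{eq:claim2} is therefore
$$\gtrsim\Ent(V_1|\xi,\bar s)+\Ent(V_2|V_1,\xi,\bar s).$$
The first term is at least $\Ent(V_1|\xi,s)$. For the second, note that $(r,\bar s)$ determines $V_1$ and $[\psi_r(s)]$. So the second term is
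$$\gtrsim\Ent([s]\,|\,r,\bar s)\ge\Ent([s]\,|\,r)-\Ent(\bar s)\gtrsim2b-b,$$
where we used \eqref{eq:mu}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:twisted}}
Let $\ell\ge2^{30}$ be a power of two with $\ell':=2^{10}\ell\le N$.

\textbf{Step 1.} \emph{Entropy is almost increasing in time:}
\begin{equation}\label{eq:mono}
\sE_j(\ell)\lesssim\sE_\ell(\ell)+90\sqrt j\qquad(\ell\le j\le N).
\end{equation}
Let $b\ge2$ and $j\ge1$. Parts (2) and (3) of Lemma~\ref{lem:basic} give
$$\sE_{j-1}(b)\approx\sH_j(b+1,b,b-1)\gtrsim\sH_j(b,b,b-1)+\sH_j(b+1,b,b)-\sE_j(b).$$
Applying \eqref{eq:twothirds} to the first term and \eqref{eq:third} to the other two, we find
$$\sE_{j-1}(b)\gtrsim\tfrac13\big(\sE_j(b-1)+\sE_j(b)+\sE_j(b+1)\big).$$

Let $(b_i)$ be the random walk from $b_0=\ell$ with independent steps uniform in $\{-1,0,1\}$. Let $\mathcal A$ be the event that it does not reach $1$ within $j-\ell$ steps. Iterating the last inequality, and dropping the nonnegative contribution of the paths that reach $1$, we obtain
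$$\sE_\ell(\ell)\gtrsim\bE\big[\mathbf 1_{\mathcal A}\,\sE_j(b_{j-\ell})\big].$$
We have $\bE|b_{j-\ell}-\ell|\le\sqrt j$. By Doob's inequality, $\mathcal A$ fails with probability at most $\sqrt j/(\ell-1)$. Lemma~\ref{lem:basic}(1) gives $\sE_j(\ell)\lesssim30\ell$ and $|\sE_j(b)-\sE_j(\ell)|\lesssim30|b-\ell|$. These bounds imply \eqref{eq:mono}.

\textbf{Step 2.} \emph{An upper bound for a long itinerary:}
\begin{equation}\label{eq:long}
(\ell-1)\sF(\ell')\lesssim30\ell^2+\frac13\sum_{j=\ell+1}^{\ell'}\sE_j(\ell).
\end{equation}
Let $2\le b\le\ell<j\le\ell'$. By parts (2) and (3) of Lemma~\ref{lem:basic}, and by \eqref{eq:twothirds},
\begin{align*}
\sH_j(j,b,b)-\sH_{j-1}(j-1,b,b)&\approx\sH_j(j,b,b)-\sH_j(j,b,b-1)\\
&\lesssim\sE_j(b)-\sH_j(b,b,b-1)\\
&\lesssim\tfrac13\big(\sE_j(b)-\sE_j(b-1)\big).
\end{align*}
Sum over $j$, using $\sF(\ell')\lesssim\sH_{\ell'}(\ell',b,b)$ and $\sH_\ell(\ell,b,b)\lesssim30\ell$. Then sum over $b$. This gives \eqref{eq:long}.

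\textbf{Step 3.} \emph{A lower bound for a short itinerary:}
\begin{equation}\label{eq:short}
\sE_\ell(\ell)\lesssim3\sF(\ell)-\ell+30.
\end{equation}
By Lemma~\ref{lem:basic}(3),
$$\sH_\ell(2b,0,0)-\sH_\ell(b,0,0)\gtrsim\sH_\ell(2b,b,b)-\sE_\ell(b).$$
Sum this over $b=1,2,4,\dots,\ell/2$. Use Lemma~\ref{lem:gain} for $b=\ell/2$ and \eqref{eq:third} for the other terms. The result is
$$\sF(\ell)\gtrsim\tfrac13\big(\sE_\ell(\ell)-\sE_\ell(1)\big)+\tfrac\ell3.$$
Since $\sE_\ell(1)\lesssim30$, this is \eqref{eq:short}.

\textbf{Step 4.} \emph{Conclusion.}

Insert \eqref{eq:mono} and \eqref{eq:short} into \eqref{eq:long}, add the inequality $\sF(\ell')\lesssim10\ell'$, and divide by $\ell\ell'$. We obtain
$$\frac{\sF(\ell')}{\ell'}\lesssim\frac{\sF(\ell)}\ell-\frac13+\frac{30\ell}{\ell'}+\frac{20+30\sqrt{\ell'}}\ell\le\frac{\sF(\ell)}\ell-\frac14.$$
Start at $\ell=2^{30}$, where $\sF(\ell)/\ell\lesssim10$, and apply this inequality $41$ times. This gives
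$$0\le\frac{\sF(N)}N\le-\frac14+O(\varepsilon).$$
Since $\varepsilon\le6N\delta_0$, this is a contradiction when $\delta_0$ is a sufficiently small absolute constant. \qed

\section{Twisted averages of the theta function and counting}

Throughout this section $T=e^t$ is large. In \S\ref{subsec:unbounded} and \S\ref{subsec:count} the form $Q$ is of type $M$.

\subsection{Passing to the unbounded function $\Theta$}\label{subsec:unbounded}

\begin{prop}\label{prop:minor}
There is $\delta_2=\delta_2(M)>0$ such that, for $T^{-3/8}\le L\le T^{1/4}$ and every interval $I\subset I_L$,
$$\Big|\int_I\theta(r+i/T)\,e^{-\pi iTr}\,dr\Big|\ll LT^{1-\delta_2}.$$
\end{prop}

\begin{proof}
By \eqref{eq:Thetatheta} and the substitution $r\mapsto-r$, it suffices to bound $\int_I\Theta(a_tu_rx_Q)e^{\pi iTr}dr$ by $O(LT^{-\delta_2})$. Put
$$R=T^{\delta_0/2},\qquad\chi=\max\big(0,\min(1,2-\alpha/R)\big).$$
By Lemma~\ref{lem:theta} and Theorem~\ref{thm:moment}, the function $\Theta(1-\chi)$ contributes $O(LR^{-\delta_1})$.

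Lemma~\ref{lem:theta} also gives $\|\Theta\chi\|_{\Lip}\ll R^{1/2}$. Let $[r_0,r_0+L]$ be the component of $I_L$ that contains $I$. Put $t'=t+\log L$ and $x=a_{-\log L}u_{r_0}x_Q$. Then
$$a_tu_{r_0+Lr}x_Q=a_{t'}u_rx,\qquad TL=e^{t'},\qquad\tfrac58t\le t'\le\tfrac54t.$$
A time $n'\in[\frac45t',t']$ for $x$ corresponds to the time $n=n'-\log L\ge\frac34t$ for $x_Q$. Thus $e^n\ge\max(1,L^{-2})$, and \eqref{eq:critical} gives \eqref{eq:nondiv} with $C_0$ depending only on $Q$. By Theorem~\ref{thm:twisted}, the function $\Theta\chi$ contributes $O(LT^{\delta_0/4-5\delta_0/8})$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}\label{subsec:count}
Let $\delta=\min(\delta_2/2,1/16)$ and $h=T^{-\delta}$. Write $\mathcal N(T)$ for the number of lattice points and $\mathcal V(T)=\frac{\pi^2}2(\det A)^{-1/2}T^2$ for the volume. Fix a smooth even function $w\ge0$, supported in $[-1,1]$, with integral one. Put
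$$\mathcal N_h(T):=\int w(u)\,\mathcal N(T+hu)\,du,\qquad\widetilde w(z):=\int w(u)e^{-\pi izu}\,du.$$
Then $\mathcal N_h(T-h)\le\mathcal N(T)\le\mathcal N_h(T+h)$, and $\mathcal V(T\pm h)=\mathcal V(T)+O(T^{1-\delta})$. So it suffices to prove that $\mathcal N_h(T)=\mathcal V(T)+O(T^{1-\delta})$ whenever $h\asymp T^{-\delta}$.

By Perron's formula, with $z=r+i/T$,
\begin{equation}\label{eq:perron}
\mathcal N_h(T)=\frac i{2\pi}\int_{\bR}\theta(z)\,e^{-\pi iTz}\,\frac{\widetilde w(hz)}z\,dr.
\end{equation}
The function $\widetilde w$ and its derivative decay rapidly in the strip $|\operatorname{Im}z|\le1$. Hence, for $L\ge1/T$, the supremum and the total variation of $\widetilde w(hz)/z$ on $I_L$ are $O(1/L)$.

\emph{The range $|r|\ge T^{-3/8}$.} Since $\theta(z)\ll T^2$, the decay of $\widetilde w$ shows that $|r|\ge T^{1/4}$ contributes $O(1)$. On each of the remaining $O(\log T)$ dyadic ranges we use Proposition~\ref{prop:minor} and partial integration. The total is $O(T^{1-\delta_2}\log T)$.

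\emph{The range $|r|\le T^{-3/8}$.} Here we use the inversion formula
$$\theta(z)=-(\det A)^{-1/2}z^{-2}\sum_{n\in\bZ^4}e^{-\pi iA^{-1}[n]/z}.$$
For the term $n=0$ we extend the integral \eqref{eq:perron} to all of $\bR$, at a cost of $O(T^{3/4})$. A residue computation then gives $\int w(u)\mathcal V(T+hu)\,du=\mathcal V(T)+O(1)$.

For $n\ne0$, the exponential has modulus $\exp(-\pi A^{-1}[n]/(T|z|^2))$. So these terms contribute $O(1)$ in total on $|r|\le T^{-3/5}$. Now let $T^{-3/5}\le L\le T^{-3/8}$, and let $r\in I_L$. The phase is $-\pi(A^{-1}[n]\operatorname{Re}(1/z)+Tr)$, and its second derivative has size $\asymp|n|^2L^{-3}$. The supremum and the total variation of the amplitude are $O(L^{-3}e^{-c|n|^2/(TL^2)})$ for some $c=c(Q)>0$. By van der Corput's lemma, any subinterval of $I_L$ contributes
$$\ll L^{-3/2}\sum_{n\ne0}|n|^{-1}e^{-c|n|^2/(TL^2)}\ll L^{-3/2}(TL^2)^{3/2}=(TL)^{3/2}.$$
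The sum over dyadic $L\le T^{-3/8}$ is $O(T^{15/16})$. All the errors are $O(T^{1-\delta})$, and the theorem follows. \qed

\subsection{Proof of Theorem~\ref{thm:char}}
One implication is Theorem~\ref{thm:main}. Conversely, suppose that $\cE_Q(T)\ll T^{1-\delta}$ with $0<\delta<1$. Then there are $C$ and $T_0$ such that $[T,T+CT^{-\delta}]$ contains a value of $Q$ for every $T\ge T_0$.

Let $B\ne0$ be integral and $\beta\in\bR$, and put $\epsilon=\|A-\beta B\|$. We may assume that $\epsilon\le\|A\|/2$, so that $|\beta|\asymp\|B\|^{-1}$. Choose $T\ge T_0$ with
$$T\in\beta(\bZ+\tfrac12),\qquad CT^{-\delta}\le|\beta|/4,\qquad T\ll\|B\|^{1/\delta}.$$
Some value $Q(m)$ lies in $[T,T+|\beta|/4]$. Its distance from $\beta\bZ$ is at least $|\beta|/4$, while $Q(m)=\beta B[m]+O(\epsilon T)$. Hence $\epsilon\gg\|B\|^{-1-1/\delta}$, and $Q$ is of type $1+1/\delta$. \qed

\begin{thebibliography}{BGHM22}

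\bibitem[BH24]{BH24} T. B\'enard and W. He, \emph{Multislicing and effective equidistribution for random walks on some homogeneous spaces}, preprint (2024).

\bibitem[BG97]{BG97} V. Bentkus and F. G\"otze, \emph{On the lattice point problem for ellipsoids}, Acta Arith. \textbf{80} (1997), 101--125.

\bibitem[BG99]{BG99} V. Bentkus and F. G\"otze, \emph{Lattice point problems and distribution of values of quadratic forms}, Ann. of Math. (2) \textbf{150} (1999), 977--1027.

\bibitem[BGHM22]{BGHM22} P. Buterus, F. G\"otze, T. Hille and G. Margulis, \emph{Distribution of values of quadratic forms at integral points}, Invent. Math. \textbf{227} (2022), 857--961.

\bibitem[DM93]{DM93} S. G. Dani and G. A. Margulis, \emph{Limit distributions of orbits of unipotent flows and values of quadratic forms}, Adv. Soviet Math. \textbf{16}, Part 1 (1993), 91--137.

\bibitem[DL72]{DL72} H. Davenport and D. J. Lewis, \emph{Gaps between values of positive definite quadratic forms}, Acta Arith. \textbf{22} (1972), 87--105.

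\bibitem[EMM98]{EMM98} A. Eskin, G. Margulis and S. Mozes, \emph{Upper bounds and asymptotics in a quantitative version of the Oppenheim conjecture}, Ann. of Math. (2) \textbf{147} (1998), 93--141.

\bibitem[EMM05]{EMM05} A. Eskin, G. Margulis and S. Mozes, \emph{Quadratic forms of signature $(2,2)$ and eigenvalue spacings on rectangular $2$-tori}, Ann. of Math. (2) \textbf{161} (2005), 679--725.

\bibitem[FFT16]{FFT16} L. Flaminio, G. Forni and J. Tanis, \emph{Effective equidistribution of twisted horocycle flows and horocycle maps}, Geom. Funct. Anal. \textbf{26} (2016), 1359--1448.

\bibitem[G\"ot04]{Got04} F. G\"otze, \emph{Lattice point problems and values of quadratic forms}, Invent. Math. \textbf{157} (2004), 195--226.

\bibitem[Hoc14]{Hoc14} M. Hochman, \emph{On self-similar sets with overlaps and inverse theorems for entropy}, Ann. of Math. (2) \textbf{180} (2014), 773--822.

\bibitem[Jar28]{Jar28} V. Jarn\'ik, \emph{\"Uber Gitterpunkte in mehrdimensionalen Ellipsoiden}, Math. Ann. \textbf{100} (1928), 699--721.

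\bibitem[Kim24]{Kim24} W. Kim, \emph{Moments of Margulis functions and indefinite ternary quadratic forms}, arXiv preprint (2024).

\bibitem[KMW26]{KMW26} W. Kim, J. Marklof and M. Welsh, \emph{Values of ternary quadratic forms at integers and the Berry--Tabor conjecture for $3$-tori}, arXiv:2601.03209.

\bibitem[KO26]{KO26} W. Kim and H. Oh, \emph{Determinant values on lattices}, arXiv:2607.18038.

\bibitem[Klo26]{Klo26} H. D. Kloosterman, \emph{On the representation of numbers in the form $ax^2+by^2+cz^2+dt^2$}, Acta Math. \textbf{49} (1926), 407--464.

\bibitem[Lan15]{Lan15} E. Landau, \emph{Zur analytischen Zahlentheorie der definiten quadratischen Formen}, Sitzungsber. Preuss. Akad. Wiss. (1915), 458--476.

\bibitem[LMW22]{LMW22} E. Lindenstrauss, A. Mohammadi and Z. Wang, \emph{Effective equidistribution for some one parameter unipotent flows}, preprint (2022).

\bibitem[LMWY25]{LMWY25} E. Lindenstrauss, A. Mohammadi, Z. Wang and L. Yang, \emph{Effective equidistribution in rank $2$ homogeneous spaces and values of quadratic forms}, preprint (2025).

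\bibitem[LMY26]{LMY26} E. Lindenstrauss, A. Mohammadi and L. Yang, \emph{Polynomially effective equidistribution for unipotent orbits in products of $\SL_2$ factors}, preprint (2026).

\bibitem[MT94]{MT94} G. A. Margulis and G. M. Tomanov, \emph{Invariant measures for actions of unipotent groups over local fields on homogeneous spaces}, Invent. Math. \textbf{116} (1994), 347--392.

\bibitem[Mum83]{Mum83} D. Mumford, \emph{Tata Lectures on Theta I}, Progr. Math. \textbf{28}, Birkh\"auser, 1983.

\bibitem[Ven10]{Ven10} A. Venkatesh, \emph{Sparse equidistribution problems, period bounds and subconvexity}, Ann. of Math. (2) \textbf{172} (2010), 989--1094.

\bibitem[Wal63]{Wal63} A. Walfisz, \emph{Weylsche Exponentialsummen in der neueren Zahlentheorie}, Deutscher Verlag der Wissenschaften, Berlin, 1963.

\end{thebibliography}

\end{document}
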